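\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Qp}{\overline{\mathbb Q}_p}

\title{Divergence of the center manifolds at the collinear solutions of the three-body problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this paper, we prove that for all but countably many mass ratios, the center manifolds of the collinear Lagrange points of the spatial circular restricted three-body problem are not analytic. Hence every formal parameterization of these manifolds diverges. Furthermore, the reduced Hamiltonian diverges in all formal canonical coordinates, the Birkhoff normal form diverges, and every local analytic first integral is a function of the energy. The divergence results also hold at Euler's solutions of the full spatial three-body problem, for almost all masses. The divergence is caused by resonances at complex masses. We show that sufficiently many of them have a non-zero coefficient by moving them, with a Galois conjugation, into a $p$-adic neighborhood of the Kepler problem.
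\end{abstract}

\section{Introduction}

Van den Berg, Hetebrij and Rink \cite{BHR} extended the parameterization method of \cite{CFL} to center manifolds. For a vector field $X$ with an equilibrium, the method asks for an embedding $K$ of the center eigenspace and a vector field $R$ on that space such that
\begin{equation}\label{inv}
X\circ K=DK\,R .
\end{equation}
Once the center component of $K$ is chosen, the Taylor coefficients of $K$ and $R$ follow from a recursion without small divisors. In the setting of maps, \cite{BHR} bounds the error of such approximations. This leaves open whether the series converge, or whether a good choice of the center component can make them converge. Non-analytic examples have long been known \cite{Strien,Sijbrand}, but they do not decide the question for a given system.

The goal of this paper is to decide it for the standard application of these expansions, the collinear points $L_1,L_2,L_3$ of the spatial circular restricted three-body problem. These equilibria are of type saddle $\times$ center $\times$ center. Their center manifolds carry the orbits used by libration point missions, and have been expanded to high order by Lie series, by Lindstedt--Poincar\'e series and by the parameterization method \cite{JM,FJ,Haro,BHM}. The series are commonly described as divergent, see for instance \cite[Section 2.2]{BHM}, but to our knowledge this has not been proved for any mass ratio. Our result is the following.

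\begin{theorem*}[Divergence of the center manifold]
For all but countably many mass ratios, at each of $L_1$, $L_2$ and $L_3$, every formal parameterization of the center manifold diverges. So does the reduced Hamiltonian, in any formal canonical coordinates. Furthermore, there is no analytic first integral near the equilibrium other than the functions of the energy.
\end{theorem*}

We also prove the divergence statements for almost all masses in the full three-body problem, see Theorem \ref{full}. The situation in the \emph{planar} restricted problem is the opposite. There the center manifold is analytic by Lyapunov's theorem, and Moser \cite{Moser} proved that the entire Birkhoff normalization converges.

Divergence is known to be typical among all analytic Hamiltonians with an elliptic equilibrium. This is due to Siegel \cite{Siegel} for the normalizing transformation, and to P\'erez-Marco \cite{PM}, Gong \cite{Gong}, Krikorian \cite{Krikorian} and Fayad \cite{Fayad} for the normal form. These results rely on the freedom to choose infinitely many Taylor coefficients, whereas the restricted problem has one parameter. The non-integrability theorems of Poincar\'e \cite{Poincare} and Yagasaki \cite{Yagasaki} concern integrals that are analytic in the mass or defined near a primary. They do not exclude a local integral at a Lagrange point.

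As in examples of Fayad \cite{Fayad}, we obtain divergence from poles in an action variable that accumulate at the origin. Our poles come from resonances $k\omega+l\nu=\sigma$ between the two center frequencies and the imaginary frequency of the saddle. These never occur for real masses, but they occur for complex masses arbitrarily near every real one. The difficulty is to show that the resonant coefficients, whose order $k+l$ is unbounded, do not vanish. We use that the resonant masses are algebraic numbers. If $k+l=p^3$ for a prime $p$, then a resonant mass typically has a conjugate that is $p$-adically small. The coefficient can then be computed modulo $p$ by first order perturbation theory. The idea of proving a complex non-degeneracy statement by reduction modulo a prime is familiar from Gleason's transversality argument for polynomials, see \cite{Epstein}.

\subsubsection*{Outline of the paper}
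Section \ref{statement} contains the precise statements. In Section \ref{criterion} we prove a general criterion for divergence. We carry out the $p$-adic computation in Section \ref{padic} and transfer it to complex masses in Section \ref{transfer}. Section \ref{proofs} completes the proofs.

\subsubsection*{Future work}
We expect that there are no exceptional mass ratios. Our proof does not locate them, so it does not settle any single prescribed value. We also do not determine the growth rate of the coefficients, or whether the center manifolds are $C^\infty$ near the equilibrium.

\subsection{Notation and conventions}
\begin{itemize}
\item A set of real parameters is \emph{negligible} if it is covered by countably many zero sets of non-zero analytic functions on connected open sets. Such a set has measure zero, and it is countable if there is one parameter.
\item We write $V=-iX$ and use a prime for $-i\,d/dt$. For a Hamiltonian equilibrium, the eigenvalues $\pm\omega_1,\dots,\pm\omega_n$ of $DV$ are the \emph{frequencies}. If they are distinct, we use complex coordinates in which
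\[
H=\sum\omega_jI_j+\dots,\qquad I_j=x_jy_j,\qquad f'=\{f,H\},\qquad \{x_j,y_j\}=1 .
\]
\item The monomial $x^\beta y^\gamma$ has \emph{weight} $\beta-\gamma\in\Z^n$. If $f$ has weight $m$ and $Z=Z(I)$, then $\{f,Z\}=(m\cdot\nabla Z)f$. The \emph{Lie transformation} generated by $\chi$ is $f\mapsto f+\{f,\chi\}+\frac12\{\{f,\chi\},\chi\}+\dots$.
\item If the $\omega_j$ are rationally independent, $B(I)$ denotes the Birkhoff normal form, which is a formal canonical invariant. The \emph{twist} is
\[
\mathcal T=\omega_1\,\partial_{I_1}\partial_{I_2}B(0)-\omega_2\,\partial_{I_1}^2B(0).
\]
It is defined, and holomorphic in parameters, as long as there is no resonance of order at most $4$. Its vanishing does not depend on the signs chosen for the $\omega_j$.
\item A vector field $V$ is \emph{reversible} if it is conjugate to $-V$ near the equilibrium.
\end{itemize}

\section{A precise formulation of the divergence theorem}\label{statement}

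We place primaries of masses $1-\mu$ and $\mu$, with $0<\mu<1$, at $(0,0,0)$ and $(1,0,0)$ in a rotating frame. If $r_1,r_2$ are the distances to them, the restricted problem reads
\begin{equation}\label{rtbp}
\begin{gathered}
\ddot x-2\dot y=\Phi_x,\qquad \ddot y+2\dot x=\Phi_y,\qquad \ddot z=\Phi_z,\\
\Phi=\frac{x^2+y^2}2-\mu x+\frac{1-\mu}{r_1}+\frac{\mu}{r_2}.
\end{gathered}
\end{equation}
It is Hamiltonian with $H=\frac12(\dot x^2+\dot y^2+\dot z^2)-\Phi$, and it is reversible under $(y,t)\mapsto(-y,-t)$. The equilibria $L_1,L_2,L_3$ lie on the $x$-axis, in $0<x<1$, $x>1$ and $x<0$ respectively.

A \emph{formal parameterization} is a formal power series $K$, with complex coefficients, that solves \eqref{inv} for some formal $R$, where $K(0)$ is the equilibrium and $DK(0)$ is an isomorphism onto the complexified center eigenspace. The formal center manifold is unique, so any two formal parameterizations differ by a formal change of variables. We call $K$ \emph{canonical} if it pulls the symplectic form back to a constant form. In that case $R$ is the Hamiltonian vector field of the \emph{reduced Hamiltonian} $H\circ K$. A series \emph{diverges} if it converges in no neighborhood of the origin.

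\begin{theorem}[Divergence of the center manifold]\label{main}
For all but countably many $\mu\in(0,1)$, the frequencies at each of $L_1,L_2,L_3$ are rationally independent and the following hold.
\begin{enumerate}[label=\Alph*)]
\item Every formal parameterization $K$ diverges. In particular, no center manifold is analytic at the equilibrium.
\item For every canonical formal parameterization $K$, the reduced Hamiltonian $H\circ K$ diverges. In particular, the Birkhoff normal form diverges.
\item Every first integral that is analytic near the equilibrium is an analytic function of $H$.
\end{enumerate}
\end{theorem}

\begin{remark}
Part A) covers the Lindstedt--Poincar\'e series, for which $R$ is in normal form. It also covers the conjugacy of \cite{BHR} for the time-one map, with any choice of the center component, since this map has the same formal center manifold. Furthermore, the center-stable manifold is not analytic. Otherwise its intersection with its image under the reversal would be an analytic center manifold.
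\end{remark}

In the full spatial three-body problem, we fix the center of mass and a non-zero angular momentum vector, and divide out the rotations about that vector. Euler's circular collinear solutions become equilibria of a system with four degrees of freedom. Their center manifolds have dimension six.

\begin{theorem}\label{full}
For all positive masses outside a negligible set, A) and B) hold at each of Euler's solutions of the reduced spatial three-body problem.
\end{theorem}

\subsection{Proof scheme}
We use four steps.
\begin{enumerate}
\item We show that the conclusions hold outside a negligible set if the twist is non-zero and resonances with non-zero coefficient accumulate at every real parameter.
\item For suitable $k+l=p^3$, we find such a resonance at a $p$-adic mass.
\item By Hilbert's irreducibility theorem, for most of these $(k,l)$ all complex resonant masses are conjugate to the $p$-adic one.
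\item We verify the twist condition, and continue the resonances from the restricted to the full problem.
\end{enumerate}

\section{A criterion for divergence}\label{criterion}

\subsection{Obstructed resonances}

Let $V$ be a formal vector field over an algebraically closed field of characteristic zero, with $V(0)=0$. Let $\omega,\nu,\sigma$ be eigenvalues of $DV(0)$. We call a resonance $k\omega+l\nu=\sigma$, with integers $k,l\ge0$ and $k+l\ge2$, \emph{obstructed} if the equation
\begin{equation}\label{trunc}
(\omega\xi\partial_\xi+\nu\eta\partial_\eta)Y=V\circ Y\mod(\xi^{k+1},\eta^{l+1})
\end{equation}
has no solution $Y=\xi e_\omega+\eta e_\nu+\dots$ with $e_\omega,e_\nu\ne0$. This property is invariant under formal changes of coordinates and under isomorphisms of the field. If $V$ is reversible, it is also invariant under changing the signs of $\omega,\nu,\sigma$ simultaneously.

For a Hamiltonian we take $(\nu,\omega,\sigma)=(\omega_1,\omega_2,\omega_3)$, and we denote the resonance by $m=(l,k,-1,0,\dots,0)$. We call it \emph{simple} if every integer relation between $\omega_1,\dots,\omega_n$ is a multiple of $m$.

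\begin{theorem}\label{crit}
Let $H_\alpha$ be a holomorphic family of reversible Hamiltonians with $n\ge3$ degrees of freedom and an equilibrium at $0$. Here $\alpha$ ranges over a complex neighborhood of a real parameter $\alpha_*$. For real $\alpha$, let $\omega_3$ be imaginary and the other frequencies real. Assume that
\begin{enumerate}
\item at $\alpha_*$ the frequencies are rationally independent and $\mathcal T\ne0$;
\item every real $\alpha$ near $\alpha_*$ is the limit of complex parameters with simple obstructed resonances for which $k,l\to\infty$.
\end{enumerate}
Then A) and B) hold for all real $\alpha$ near $\alpha_*$ outside a negligible set. If $n=3$, so does C).
\end{theorem}

\subsection{A normal form along the Lyapunov family}

Write $J=I_1$ and $\zeta=(x_2,y_2,\dots,x_n,y_n)$. We expand in $\zeta$, with coefficients that are functions of $(x_1,y_1,\alpha)$. The next two lemmas use only that the frequencies at $\alpha_*$ are rationally independent, and they hold for all $n\ge2$.

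\begin{lemma}\label{floquet}
After a holomorphic canonical transformation, tangent to the identity and holomorphic in $\alpha$ near $\alpha_*$, we have
\[
H=H_0(J,\alpha)+\sum_{j\ge2}\Omega_j(J,\alpha)I_j+O(\zeta^3).
\]
\end{lemma}

\begin{proof}
Since $\omega_j/\omega_1\notin\Z$ for $j\ge2$, Lyapunov's center theorem gives a holomorphic invariant surface tangent to the $(x_1,y_1)$-plane. See \cite[\S\S16--17]{SM}, where the majorant estimates are uniform in parameters. By Darboux's theorem we may assume that this surface is $\{\zeta=0\}$, so that $H$ has no terms linear in $\zeta$. Normalization converges in one degree of freedom, so we may also assume that $H=H_0(J,\alpha)$ on the surface. Put $\Omega_1=\partial_JH_0$.

For $\theta\in\R$, let $\Psi_\theta$ be the linearized flow of $V$ on the normal bundle for time $i\theta/\Omega_1$. It covers the rotation $(e^{i\theta}x_1,e^{-i\theta}y_1)$. The map $\Psi_{2\pi}$ preserves the fibers, and over the origin it has the distinct eigenvalues $e^{\pm2\pi i\omega_j/\omega_1}$. Its eigenvalues nearby are rotation invariant, so they equal $e^{\pm2\pi i\Omega_j/\Omega_1}$ for holomorphic $\Omega_j(J,\alpha)$ with $\Omega_j(0,\alpha)=\omega_j$.

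On the corresponding bundle of eigenlines, $e^{\mp i\theta\Omega_j/\Omega_1}\Psi_\theta$ is a circle action that is trivial over the origin. Averaging gives a non-vanishing invariant section. The symplectic product of two of these sections vanishes unless their eigenvalues are reciprocal, and then it is a function of $(J,\alpha)$. After rescaling, the sections therefore form a symplectic matrix $S(x_1,y_1,\alpha)$ with $S(0,0,\alpha)=\mathrm{Id}$. It diagonalizes the normal variational equation.

Let $\chi$ be the quadratic form in $\zeta$ with Hamiltonian matrix $\log S$. The time-one map of $\chi$, in all variables, fixes $\{\zeta=0\}$ and has normal derivative $S$. It is the remaining transformation.
\end{proof}

Fix a polydisc $D=\{|x_1|^2,|y_1|^2,|\alpha-\alpha_*|<r_*\}$ on which all coefficients of $H$ are holomorphic and the functions $\Omega_j$ and $1/\Omega_1$ are bounded. Put $\delta_m=\sum_j m_j\Omega_j(J,\alpha)$ for $m\in\Z^n$. For a subgroup $M\subset\Z^n$, let $\mathcal R_M$ be the ring of quotients of holomorphic functions on $D$ by finite products of the $\delta_m$ with $m\notin M$. It is closed under differentiation.

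\begin{lemma}\label{partial}
By Lie transformations with generators in $\mathcal R_M[\zeta]$ of order at least $3$ in $\zeta$, all terms of $H$ with weight outside $M$ can be removed up to any given order in $\zeta$.
\end{lemma}

\begin{proof}
A generator $\chi$ of weight $m$ and degree $d\ge3$ in $\zeta$ changes $H$ by $-\delta_m\chi+O(\zeta^{d+1})$. So at degree $d$ we divide each term of weight $m\notin M$ by $\delta_m$. A monomial in $\zeta$ determines $m_2,\dots,m_n$, and then $|\delta_m|\ge1$ on $D$ for all but finitely many $m_1$. Hence the sum over $m_1$ converges to an element of $\mathcal R_M$.
\end{proof}

Note that $D$ does not shrink with the order. If $\delta_m(0,\alpha)\neq0$ for all $m\notin M$, then expansion at the origin turns these transformations into formal canonical transformations of $H_\alpha$.

\subsection{A pole of the Birkhoff normal form}

Let $m=(l,k,-1,0,\dots,0)$ with $k\ge2$ and $l\ge1$. Lemma \ref{partial} with $M=\Z m$ gives
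\begin{equation}\label{resnf}
H=Z(I)+P_++P_-+O(\zeta^{2k+1}),
\end{equation}
where $P_+=\Gamma_+(I)x_1^lx_2^ky_3$ and $P_-=\Gamma_-(I)y_1^ly_2^kx_3$. Let $\gamma_\pm(J,\alpha)$ be the value of $\Gamma_\pm$ at $\zeta=0$. Let $Z_k(J,\alpha)$ and $B_k(J,\alpha)$ be the coefficients of $I_2^k$ in $Z$ and $B$ at $I_3=\dots=I_n=0$. We have $\gamma_\pm,Z_k\in\mathcal R_{\Z m}$.

\begin{lemma}\label{pole}
\begin{enumerate}[label=\roman*)]
\item If $m$ is simple and obstructed at $\alpha$, then $\gamma_\pm(0,\alpha)\ne0$.
\item If the frequencies at $\alpha$ are rationally independent, then
\begin{equation}\label{Bk}
B_k=Z_k+\frac{\gamma_+\gamma_-J^l}{\delta_m}.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
i) If $\gamma_+(0,\alpha)=0$, then $x_1=\eta$, $x_2=\xi$, with all other coordinates zero, solves \eqref{trunc} for the Hamiltonian \eqref{resnf}. If $\gamma_-(0,\alpha)=0$, then $y_1=\eta$, $y_2=\xi$ solves it for $-V$, and we use reversibility.

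ii) The generator $\chi=(P_+-P_-)/(m\cdot\nabla Z)$ has order $k+1$ in $\zeta$. Since $3k-1>2k$, it transforms \eqref{resnf}, modulo $O(\zeta^{2k+1})$, into
\[
Z+\tfrac12\{P_++P_-,\chi\}\equiv Z+\frac{\gamma_+\gamma_-J^l}{\delta_m}\left(I_2^k-k^2I_2^{k-1}I_3\right).
\]
This has weight zero, and the rest of the normalization does not change it.
\end{proof}

The same computation at low order will give the twist condition.

\begin{lemma}\label{twist}
Suppose that in a holomorphic family of reversible Hamiltonians, the resonance $2\omega_1=\omega_3$ is simple and obstructed at a complex parameter $\alpha$, and does not hold identically. Then $\mathcal T\not\equiv0$ near $\alpha$.
\end{lemma}

\begin{proof}
Near $\alpha$ we can bring $H$ holomorphically into the form $Z(I)+\gamma_+x_1^2y_3+\gamma_-y_1^2x_3$ up to total degree $4$. As above, $\gamma_\pm(\alpha)\ne0$. Removing the cubic terms adds $\gamma_+\gamma_-(I_1^2-4I_1I_3)/(2\omega_1-\omega_3)$ to $Z$. So $\mathcal T$ is unbounded near $\alpha$.
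\end{proof}

\subsection{Proof of Theorem \ref{crit}}

\textbf{The negligible set.} Put $\rho=\Omega_2/\Omega_1$. Since $\Omega_j(J)=\partial_{I_j}B(J,0,\dots,0)$, we have $\partial_J\rho(0,\alpha_*)=\mathcal T/\omega_1^2\ne0$. So the equation
\[
\rho=t_1+t_2\,\Omega_3/\Omega_1
\]
has a unique small solution $J=\mathcal J(\alpha,t_1,t_2)$. It is holomorphic for $\alpha$ in a complex ball $\mathcal V$ around $\alpha_*$ and $(t_1,t_2)$ in an open neighborhood $\mathcal N$ of $(\rho(0,\alpha_*),0)$. We shrink $\mathcal V$ so that $(\rho(0,\alpha),0)\in\mathcal N$ for all $\alpha\in\mathcal V$ and assumption 2 holds at its real points.

Call $m=(l,k,-1,0,\dots,0)$, with $k\ge2$ and $l\ge1$, \emph{admissible} if $(-l/k,1/k)\in\mathcal N$ and $m$ is simple and obstructed at some $\alpha_m\in\mathcal V$. Then $J_m(\alpha)=\mathcal J(\alpha,-l/k,1/k)$ is a zero of $\delta_m(\cdot,\alpha)$, and $J_m(\alpha_m)=0$. Consider the numerators of $\gamma_\pm$ and the functions $\delta_{m'}$ with $m'\notin\Z m$, all evaluated at $(J_m(\alpha),\alpha)$. They are holomorphic on $\mathcal V$, and they are non-zero at $\alpha_m$ by Lemma \ref{pole} and simplicity.

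We discard the real zeros of these functions, for all admissible $m$. We also discard the parameters with rationally dependent frequencies. Together they form a negligible set. Fix a remaining real $\alpha\in\mathcal V$.

Apply assumption 2 at any real $\alpha'\in\mathcal V$. Along the resulting sequence, $-l/k\to\rho(0,\alpha')$. We thus obtain admissible resonances with
\begin{equation}\label{limit}
k\to\infty\qquad\text{and}\qquad J_m(\alpha)\to\mathcal J(\alpha,\rho(0,\alpha'),0).
\end{equation}
For $\alpha'=\alpha$ the limit is $0$. Moreover, $J_m(\alpha)\ne0$ because $\alpha$ is not resonant.

\medskip\noindent\textbf{Proof of B) and A).} Suppose that $H\circ K$ converges for a canonical $K$. The restriction of a Birkhoff transformation to $x_3=y_3=0$ is also a canonical parameterization, so the Birkhoff normal form of $H\circ K$ is $B|_{I_3=0}$. Apply Lemmas \ref{floquet} and \ref{partial} to $H\circ K$, with $M=\{0\}$. We find an $r_0>0$ such that \emph{every} $B_k$ is meromorphic in $|J|<r_0$, with poles only at zeros of the $\delta_{m'}$ with $m'\ne0$ and $m'_3=0$.

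Choose an admissible $m$ with $|J_m(\alpha)|<r_0$. By \eqref{Bk}, $B_k$ has a pole at $J_m(\alpha)$. But none of these $\delta_{m'}$ vanishes there, since $m'\notin\Z m$. This contradiction proves B). If some formal parameterization converged, Darboux's theorem would give a convergent canonical one. So A) follows from B).

\medskip\noindent\textbf{Proof of C).} We adapt Poincar\'e's argument \cite[Chapter V]{Poincare}. Let $n=3$ and let $F$ be a holomorphic first integral. On $\zeta=0$ it is a function of $J$, hence of $H$. After subtracting a function of $H$, we may assume that $F$ vanishes on $\zeta=0$. Suppose that $F\neq0$, and let $F_d$ be its lowest order part in $\zeta$, of degree $d\ge1$. The equation $\{F,H\}=0$ in degree $d$ shows that $F_d$ has weight zero, so $F_d=F_d(J,I_2,I_3)$.

Take an admissible $m$ with $k\ge d$ and $J_m(\alpha)$ small. Passing to the coordinates of \eqref{resnf} does not change $F_d$. By induction on the degree, $\{F,H\}=0$ implies that up to degree $d+k-1$, all weights of $F$ lie in $\Z m$, and hence in $\{0,\pm m\}$. Let $F^0(I)$ and $F^+(I)x_1^lx_2^ky_3$ be the parts of weight $0$ and $m$. The weight $m$ part of $\{F,H\}=0$ reads
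\[
(m\cdot\nabla Z)F^+=(m\cdot\nabla F^0)\Gamma_++O(\zeta^{d-1}).
\]
The right side is $O(\zeta^{d-2})$, and $m\cdot\nabla Z=\delta_m+O(\zeta^2)$. Hence $F^+=O(\zeta^{d-2})$, and in degree $d-2$ we get
\[
\delta_mF^+_{d-2}=\gamma_+\,(k\partial_{I_2}-\partial_{I_3})F_d .
\]
No denominator vanishes at $J_m(\alpha)$, so $(k\partial_{I_2}-\partial_{I_3})F_d=0$ at $J=J_m(\alpha)$. Dividing by $k$, we find that $\partial_{I_2}F_d$ vanishes at all small limits in \eqref{limit}.

The function $\rho(0,\cdot)$ is not constant, since otherwise $\omega_3/\omega_1=l+k\rho$ would be real at parameters tending to $\alpha_*$. So these limits accumulate at $0$, and $\partial_{I_2}F_d\equiv0$. Then $\partial_{I_3}F_d$ vanishes along a sequence $J_m(\alpha)\to0$, hence identically. This gives the contradiction $F_d=0$. \qed

\section{An obstructed resonance near the Kepler problem}\label{padic}

\subsection{An algebraic family}

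Exchanging the primaries turns $L_2$ into $L_3$, so we only consider $L_1$ and $L_3$. Put $\epsilon=1$ for $L_1$ and $\epsilon=-1$ for $L_3$. At the equilibrium $(a,0,0)$ we have $r_1=\epsilon a$ and $r_2=1-a$, and $\Phi_x=0$ gives
\begin{equation}\label{mu}
\mu=\frac{(a^3-\epsilon)(a-1)^2}{\Delta},\qquad \Delta=(a^2-\epsilon)(a-1)^2-a^2 .
\end{equation}
We use $a$ as the parameter and call it \emph{regular} if $a(a-1)\Delta\ne0$. The above values fix the branches of $r_1$ and $r_2$ for all regular $a$. With $w=x+iy$ and $\bar w=x-iy$, equation \eqref{rtbp} becomes
\begin{equation}\label{weq}
w''+2w'=-2\Phi_{\bar w},\qquad \bar w''-2\bar w'=-2\Phi_w,\qquad z''=-\Phi_z .
\end{equation}
From now on, barred variables are independent variables. The Taylor series of \eqref{weq} at the equilibrium is a reversible vector field $V_a$ with coefficients in $\Q(a)$. It makes sense for regular $a$ in any field of characteristic zero.

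The linearization of \eqref{rtbp} is
\begin{equation}\label{lin}
\ddot x-2\dot y=(1+2c)x,\qquad \ddot y+2\dot x=(1-c)y,\qquad \ddot z=-cz,
\end{equation}
where
\begin{equation}\label{c1}
c=c(a)=\frac{1-\mu}{r_1^3}+\frac\mu{r_2^3}=1-\frac{(a^3-\epsilon)(a^2-3a+3)}{(a-1)\Delta}.
\end{equation}
In lowest terms,
\begin{equation}\label{c2}
c=-\frac{2(a^2-a+2)}{\Delta}\quad(\epsilon=1),\qquad c=-\frac{2(2a^2-3a+2)}{(a-1)\Delta}\quad(\epsilon=-1).
\end{equation}
In particular, $a$ is regular if $c(a)\ne4,\infty$. The planar frequencies $\pm\omega,\pm\sigma$ and the vertical frequencies $\pm\nu$ satisfy
\begin{equation}\label{triple}
\nu^2=c,\qquad \omega^2+\sigma^2=2-c,\qquad \omega^2\sigma^2=(1+2c)(1-c).
\end{equation}
We call any solution $(\omega,\nu,\sigma)$ of \eqref{triple} a \emph{triple over} $c$. Note that $\omega^2=\nu^2$ or $\sigma^2=\nu^2$ only if $c=1$.

\begin{proposition}\label{key}
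Let $p>7$ be prime, let $h$ be odd with $1\le h\le p$, and put
\begin{equation}\label{kl}
l=p(p-1)h,\qquad k=p^3-l .
\end{equation}
Then there are a regular $a\in\Qp$ and a triple over $c(a)$ such that $k\omega+l\nu=\sigma$ is an obstructed resonance of $V_a$.
\end{proposition}

The proof takes the rest of this section. We denote the valuation ring of $\Qp$ by $\mathcal O$.

\subsection{A $p$-adically small mass}

Near $(\sigma,c,\omega,\nu)=(0,1,1,1)$, the equations \eqref{triple} determine $c=1-\sigma^2/3+\dots$, $\omega$ and $\nu$ as elements of $1+\sigma^2\Z_p[[\sigma^2]]$. The resonance becomes $\sigma=p^3+O(\sigma^2)$. By Hensel's lemma it has a solution with
\[
\sigma\equiv p^3,\qquad c\equiv\omega\equiv\nu\equiv1\pmod{p^6},\qquad c\ne1 .
\]
Let $a_0$ be a primitive cube root of unity if $\epsilon=1$, and let $a_0=-1$ if $\epsilon=-1$. The norms of $a_0-1$, $\Delta(a_0)$ and $a_0^2-3a_0+3$ involve only the primes $2$, $3$ and $7$. So \eqref{c1} shows that $c(a_0)=1$ and that $c'(a_0)$ is a unit. Hensel's lemma gives an $a\equiv a_0\pmod{p^6}$ with $c(a)=c$. By \eqref{mu},
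\[
0\ne\mu\in p^6\mathcal O,\qquad\text{and}\qquad b:=1/a\text{ and }1-b\text{ are units.}
\]

We divide the coordinates by $a$, which moves the equilibrium to $(1,0,0)$. Using $\Phi_x=0$ at the equilibrium, the potential in \eqref{weq} becomes
\begin{equation}\label{W}
\Phi=\frac{w\bar w}2+\frac1r+\mu W,\qquad
W=-\frac b2(w+\bar w)+\Big(\frac{b^3}{(1-b)^2}-b\Big)\frac1r-\frac{b^3}{\tilde r}.
\end{equation}
Here $r^2=w\bar w+z^2$ and $\tilde r^2=r^2+b^2-b(w+\bar w)$, with $r=1$ and $\tilde r=1-b$ at the equilibrium. The Taylor coefficients of $W$ lie in $\mathcal O$, and its gradient vanishes at the equilibrium. Thus $V_a=V_0+\mu V_1$, where $V_0$ is the rotating Kepler problem near a circular orbit and $V_1$ has integral coefficients.

\subsection{Kepler elements}

Consider a Kepler ellipse with semi-major axis $\Lambda^2$, eccentricity $2\beta/(1+\beta^2)$, eccentric anomaly $E$ and inclination $\iota$. Let $\varpi$ and $\varpi_0$ be the longitudes of its pericenter and node in the rotating frame. Put
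\[
U=e^{i(E+\varpi)},\qquad s=\beta e^{-i\varpi},\qquad \tau=-i\tan(\iota/2)e^{-i\varpi_0}.
\]
The classical formulas for elliptic motion become
\begin{equation}\label{elements}
\begin{gathered}
w=\frac{w_0-\bar\tau^2\bar w_0}{1+\tau\bar\tau},\qquad
\bar w=\frac{\bar w_0-\tau^2w_0}{1+\tau\bar\tau},\qquad
z=\frac{\tau w_0+\bar\tau\bar w_0}{1+\tau\bar\tau},\\
w_0=\frac{\Lambda^2U(1-\bar s/U)^2}{1+s\bar s},\quad
\bar w_0=\frac{\Lambda^2(1-sU)^2}{U(1+s\bar s)},\quad
r=\frac{\Lambda^2(1-sU)(1-\bar s/U)}{1+s\bar s}.
\end{gathered}
\end{equation}
The field $V_0$ is given by
\[
s'=s,\quad\tau'=\tau,\quad\bar s'=-\bar s,\quad\bar\tau'=-\bar\tau,\quad\Lambda'=0,\quad \frac{U'}U=\frac1{\Lambda r}-1,
\]
and the velocities are obtained by applying $V_0$ to \eqref{elements}. These identities hold for real orbits, and hence as identities of power series in $s,\tau,\bar s,\bar\tau$, $\ell=\Lambda-1$ and $v=U-1$. The series for the positions and velocities have integer coefficients, and to first order
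\begin{align*}
w&=1+2\ell+v-2\bar s,&\bar w&=1+2\ell-v-2s,&z&=\tau+\bar\tau,\\
w'&=-3\ell+s+3\bar s,&\bar w'&=3\ell-3s-\bar s,&z'&=\tau-\bar\tau .
\end{align*}
So this change of variables is invertible over $\Z[1/2]$.

Next, we replace $\Lambda$ and $U$ by
\[
N=\Lambda^{-3}-1,\qquad \phi=\log U-\frac{sU-\bar s/U}{1+s\bar s}.
\]
Kepler's equation says that $V_0\phi=N$. In the coordinates $Y=(s,\tau,\bar s,\bar\tau,N,\phi)$, the field $V_a$ therefore reads
\begin{equation}\label{AY}
Y'=AY+\mu G(Y),\qquad AY=(s,\tau,-\bar s,-\bar\tau,0,N).
\end{equation}
We have $G(0)=0$. Since $d\phi$ has integral coefficients, the components of $G$ lie in
\[
\mathcal S=\mathcal O[[s,\tau,\bar s,\bar\tau,N,U-1]] ,
\]
and $DG(0)$ is integral. Finally, the Kepler energy $-1/(2\Lambda^2)$ changes at the rate $\mu\dot E\,\partial_EW$, where $\dot E=1/(\Lambda r)$ is the unperturbed rate. Hence
\begin{equation}\label{G5}
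G_5=-\frac{3}{\Lambda^2r}\,U\partial_UW .
\end{equation}

\subsection{A congruence}

As a series in $\phi$, $U$ is not integral. We therefore work in the ring
\[
\mathcal A=\Big\{\sum f_{\kappa\lambda}\frac{\xi^\kappa}{\kappa!}\eta^\lambda\ \Big|\ f_{\kappa\lambda}\in\mathcal O\Big\},
\]
and we write $[f]_{\kappa\lambda}$ for the coefficient of $\xi^\kappa\eta^\lambda/\kappa!$ in a series $f$. Let $u(\xi)$ be the solution of $u=\xi e^u$. Then $u=\sum\kappa^{\kappa-1}\xi^\kappa/\kappa!$ and $e^u=\sum(\kappa+1)^{\kappa-1}\xi^\kappa/\kappa!$ lie in $\mathcal A$. Along the Kepler solution $Y_0=(\xi,\eta,0,0,0,0)$ we have $U=e^u$ and $sU=u$.

\begin{lemma}\label{subst}
If $Y\in Y_0+p\mathcal A^6$ has no constant term, then $G(Y)\in\mathcal A^6$ and $G(Y)\equiv G(Y_0)\pmod{p\mathcal A^6}$.
\end{lemma}

\begin{proof}
Write $U=e^{u+\psi}$ along $Y$. Then
\[
\psi=\phi-u+\frac{se^{u+\psi}-\bar se^{-u-\psi}}{1+s\bar s}.
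\]
This determines $\psi$ degree by degree, since $s$ and $\bar s$ have no constant term. If $\psi\in p\mathcal A$, then $e^{\pm\psi}\in1+p\mathcal A$, and the right side is congruent to $\xi e^u-u=0$. By induction on the degree, $\psi\in p\mathcal A$. Thus $U\equiv e^u$, and the lemma follows from $G\in\mathcal S^6$.
\end{proof}

\begin{lemma}\label{congr}
If \eqref{trunc} has a solution with $e_\omega,e_\nu\neq0$, then $[G_5(Y_0)]_{kl}\equiv0\pmod p$.
\end{lemma}

\begin{proof}
Let $Y$ be such a solution for \eqref{AY}. We may assume that it has degree at most $k$ in $\xi$ and at most $l$ in $\eta$. Since $c\ne1$, the eigenvector $e_\omega$ is planar and $e_\nu$ is vertical. We rescale $\xi$ and $\eta$ so that both are integral and have a unit entry. Modulo $p$ they lie in the kernel of $A-1$, so after a further scaling the linear part of $Y$ is congruent to $Y_0$.

Let $Y^{<d}$ be the part of $Y$ of total degree less than $d$. For $\kappa\le k$, $\lambda\le l$ and $d=\kappa+\lambda\ge2$, equation \eqref{trunc} gives
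\begin{equation}\label{rec}
\big(\theta-A-\mu DG(0)\big)[Y]_{\kappa\lambda}=\mu\,[G(Y^{<d})]_{\kappa\lambda},
\end{equation}
where $\theta=\kappa\omega+\lambda\nu\equiv d\pmod{p^6}$. The non-zero entries of $(\theta-A)^{-1}$ are $(\theta\pm1)^{-1}$, $\theta^{-1}$ and $\theta^{-2}$. If $2\le d<p^3$, then $d$ has valuation at most $2$, and $d\pm1$ have valuation at most $3$. So $\mu(\theta-A)^{-1}$ is divisible by $p^2$. By Lemma \ref{subst} and induction on $d$, we conclude that $Y^{<p^3}\in Y_0+p\mathcal A^6$.

For $(\kappa,\lambda)=(k,l)$ we have $\theta=\sigma$. Let $e^*$ be a left null vector of $\sigma-A-\mu DG(0)$ that is integral and has a unit entry. Then $e^*A\equiv0\pmod p$. So the fifth entry of $e^*$ is a unit, and the others are divisible by $p$. We apply $e^*$ to \eqref{rec}, divide by $\mu$, and use Lemma \ref{subst} once more.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
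By Lemma \ref{congr}, it suffices to show that $[G_5(Y_0)]_{kl}$ is a unit. On the set $\bar s=\bar\tau=N=0$ we use the variables $u=sU$, $U$ and $\tau$. There \eqref{elements} gives $r=1-u$, $w=U$ and $\bar w=(1-u)^2/U-\tau^2U$, so
\[
\tilde r^2=Q+b\tau^2U,\qquad Q=(1-u)^2(1-b/U)+b^2-bU .
\]
Put $j=l/2$. By \eqref{W}, the coefficient of $\tau^l$ in $W$ is $-b^3\binom{-1/2}{j}(bU/Q)^jQ^{-1/2}$.

Write $\vartheta=U\partial_U$, taken at fixed $u$. The operator $U\partial_U$ in \eqref{G5} is taken at fixed $s$, so it equals $u\partial_u+\vartheta$. Differentiation along the curve $U=e^u$ is $\partial=\partial_u+\vartheta$. Lagrange's inversion formula for $\xi=ue^{-u}$ states that $k!$ times the coefficient of $\xi^k$ in $f(u)$ is the $k$-th derivative of $(1-u)e^{ku}f(u)$ at $0$. Hence
\begin{equation}\label{lagr}
[G_5(Y_0)]_{kl}=3b^3\binom{-1/2}{j}\,\partial^k\Big(U^k(u\partial_u+\vartheta)\big((bU/Q)^jQ^{-1/2}\big)\Big)\Big|_{u=0,\,U=1}.
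\end{equation}

We evaluate this in $(\mathcal O/p\mathcal O)[[u,U-1]]$, where the $p$-th power of a derivation is a derivation. Comparing values on $u$ and $U$ gives $\partial^p=\vartheta^p=\vartheta$. Since $k/p=1+(p-1)(p+1-h)$, it follows that $\partial^k=\vartheta$. Furthermore, $p$ divides $k$ and $j$, so all derivatives of $U^k$ and $(bU/Q)^j$ vanish. At $(u,U)=(0,1)$ we have $Q=(1-b)^2$, $\vartheta Q=0$ and $\vartheta^2Q=-2b$, so that $\vartheta^2Q^{-1/2}=b/(1-b)^3$. Thus \eqref{lagr} becomes
\[
[G_5(Y_0)]_{kl}\equiv\frac{3\,b^{j+4}}{(-4)^j(1-b)^{2j+3}}\binom{2j}{j}\pmod p .
\]
Finally, $j=\frac{h-1}2p^2+\frac{p-h}2p$. All digits of $j$ in base $p$ are less than $p/2$, so $\binom{2j}j$ is prime to $p$ by Kummer's theorem.
\end{proof}

\section{Obstructed resonances at complex masses}\label{transfer}

\subsection{An irreducible polynomial}

Over a generic $c$ there are eight triples up to a common sign.

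\begin{lemma}\label{mono}
Analytic continuation in $a$ permutes these eight classes transitively.
\end{lemma}

\begin{proof}
By \eqref{c1}, $c-1$ has a simple zero. A loop around it changes the sign of one of $\omega,\sigma$ and fixes the other two frequencies. By \eqref{c2}, $c$ has a simple zero. A loop around it exchanges $\omega^2$ and $\sigma^2$, because $(\omega^2-\sigma^2)^2=c(9c-8)$. Up to a common sign, these loops generate the exchange and all sign changes.
\end{proof}

The resonances $k\omega+l\nu=\sigma$ occur at the zeros of
\[
\Pi(c,k,l)=\prod_{\pm,\pm}(k\omega\pm l\nu\pm\sigma)(k\sigma\pm l\nu\pm\omega)\in\Z[c,k,l].
\]
As $c\to\infty$, the squares of the planar frequencies are asymptotic to $c$ and $-2c$. So $\Pi$ has degree exactly $4$ in $c$ for all integers $k\ge1$ and $l$. Let $q(a)$ be the denominator in \eqref{c2}. Substituting \eqref{kl}, we define
\[
f(a,p,h)=q(a)^4\,\Pi\big(c(a),k,l\big)\in\Z[a,p,h].
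\]

\begin{lemma}\label{hilbert}
For every $\beta\in(0,1)$ there are primes $p\to\infty$ and odd integers $h$ with $h/p\to\beta$ such that $f(\cdot,p,h)$ is irreducible over $\Q$.
\end{lemma}

\begin{proof}
We first treat $p$ and $h$ as variables. Up to sign, the eight factors of $\Pi$ are
\[
p^3\omega-\sigma-p(p-1)(\omega-\nu)h,
\]
one for each class of triples. The root in $h$, as a function of $p$, determines the ratios $\omega:\nu:\sigma$. Since $\omega^2+\nu^2+\sigma^2=2$, it determines the class. So the eight roots are distinct, and by Lemma \ref{mono}, $f$ is irreducible in $\C(a,p)[h]$.

If a factor vanishes identically in $h$, then $p^3\omega=\sigma$ and $p(p-1)(\omega-\nu)=0$. As $\omega=\nu$ implies $\omega^2=1$ and $\sigma=0$, this happens at only finitely many points $(a,p)$. Furthermore, $f$ does not vanish identically at a root of $q$, because $\Pi$ has degree $4$. So $f$ has no non-constant factor in $\C[a,p]$, and $f$ is irreducible.

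We now use Cohen's quantitative form of Hilbert's irreducibility theorem, see \cite{Cohen} and \cite[Sections 3.3--3.4]{Serre}. It states that if $f\in\Q[a,t_1,t_2]$ is irreducible and involves $a$, then $f(\cdot,t_1,t_2)$ is irreducible for all but $O(T^{3/2}\log T)$ integer pairs with $|t_1|,|t_2|\le T$. On the other hand, for any open interval in $(0,1)$, the number of pairs with $p\le T$ prime, $h$ odd and $h/p$ in that interval is at least a positive constant times $T^2/\log T$ for large $T$. The lemma follows.
\end{proof}

\subsection{A sequence of resonances}

For real $c>1$ we choose an analytic triple with $\omega>0>\nu$ and $\sigma$ imaginary, and we extend it to nearby complex $c$. We say that a resonance is \emph{isolated} if it generates all integer relations between $1,\omega,\nu,\sigma$. An isolated resonance is simple.

A resonance $k\omega+l\nu=\sigma$ is isolated as soon as
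\begin{equation}\label{isol}
\omega/\nu\text{ and }\sigma/\nu\text{ are not both real, and }[\Q(\nu):\Q]>2 .
\end{equation}
Indeed, a second homogeneous relation would make both ratios rational. A relation involving $1$ would put the triple on a rational line. That line is not contained in the sphere $\omega^2+\nu^2+\sigma^2=2$, so it meets the sphere in points of degree at most $2$.

\begin{proposition}\label{dense}
For every $c_0>1$ there are non-real $c_i\to c_0$ with isolated resonances $k_i\omega+l_i\nu=\sigma$, where $k_i,l_i\to\infty$, that are obstructed for every $V_a$ with $c(a)=c_i$.
\end{proposition}

\begin{proof}
Let $\beta\in(0,1)$ be the value of $\omega/(\omega-\nu)$ at $c_0$. Take $p,h$ from Lemma \ref{hilbert} and $k,l$ from \eqref{kl}. Near $c_0$ we have, uniformly,
\[
p^{-3}(k\omega+l\nu-\sigma)\to(1-\beta)\omega+\beta\nu .
\]
The limit vanishes at $c_0$. It does not vanish identically, since $\omega/\nu$ tends to $-1$ as $c\downarrow1$ and differs from $-1$ for $c>1$. Hurwitz's theorem gives resonant values $c_i\to c_0$. They are not real, because $\sigma$ is imaginary for real $c$. Irreducibility of $f(\cdot,p,h)$ implies that of $\Pi(\cdot,k,l)$, so $c_i$ has degree $4$ over $\Q$. Hence \eqref{isol} holds for large $i$.

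Let $c(a)=c_i$. Both $a$ and the $p$-adic parameter of Proposition \ref{key} are roots of the irreducible polynomial $f(\cdot,p,h)$. So some field isomorphism $\Qp\to\C$ maps the latter to $a$. It maps the $p$-adic triple to a triple over $c_i$ for which the resonance $(k,l)$ holds and is obstructed for $V_a$. This triple has the form $(\pm\omega,\pm\nu,\pm\sigma)$ or $(\pm\sigma,\pm\nu,\pm\omega)$. Since our resonance is simple, $k\ge2$ and $l\ge1$, it must be $\pm(\omega,\nu,\sigma)$. By reversibility, the sign does not matter.
\end{proof}

\begin{lemma}\label{low}
There are an $a\in\C$ with $c(a)\notin\R$ and a triple over $c(a)$ for which $2\nu=\sigma$ is an isolated obstructed resonance of $V_a$.
\end{lemma}

\begin{proof}
By \eqref{triple}, this resonance occurs at the two non-real roots of $18c^2-7c+1$. There $\omega^2/\nu^2=2/c-5$ is not real. Also, $c$ is not a square in $\Q(c)$, since its norm is $1/18$. So \eqref{isol} holds.

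With $z=\eta+\dots$, the coefficients $\hat x,\hat y$ of $\eta^2$ in a solution of \eqref{trunc} must satisfy
\[
(4\nu^2+1+2c)\hat x+4i\nu\hat y=-\tfrac12\Phi_{xzz},\qquad -4i\nu\hat x+(4\nu^2+1-c)\hat y=0 .
\]
The matrix is singular and its second row is non-zero. So the resonance is obstructed if $\Phi_{xzz}\ne0$ at the equilibrium. By \eqref{rtbp} and \eqref{mu},
\[
\Phi_{xzz}=-3\,\frac{\epsilon(a^2-3a+3)(a-1)^2+a(a^3-\epsilon)}{a(a-1)^2\Delta}.
\]
This vanishes for at most three regular $a$: the numerator has the root $1$ if $\epsilon=1$, and it is cubic if $\epsilon=-1$.

The two conjugate values of $c$ have equally many preimages $a$. If each had only one, then by the Riemann--Hurwitz formula $c(a)$ would have no other critical point. But \eqref{c2} shows that $c$ has a multiple zero at infinity. So there are at least four preimages, and one of them has $\Phi_{xzz}\ne0$.
\end{proof}

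\section{Divergence of the center manifolds}\label{proofs}

\subsection{Proof of Theorem \ref{main}}

We take $\alpha=a$ and $(\omega_1,\omega_2,\omega_3)=(\nu,\omega,\sigma)$. The physical values of $a$ form an interval, on which $c>1$. Since $c(a)$ is an open map, Proposition \ref{dense} gives assumption 2 of Theorem \ref{crit} at every point of this interval.

An integer relation that holds identically in $a$ would be a multiple of each of these simple resonances, and hence zero. So the frequencies are rationally independent for all but countably many $a$. By Lemmas \ref{low} and \ref{twist}, some branch of the twist is not identically zero, and by Lemma \ref{mono} the same holds for every branch. Thus assumption 1 holds for all but countably many $a_*$.

Countably many of the neighborhoods given by Theorem \ref{crit} cover all such $a_*$. So A), B) and C) hold for all but countably many $a$, and hence for all but countably many $\mu$. \qed

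\subsection{Proof of Theorem \ref{full}}

\textbf{The parameters.} Let $\mu_0$ be the middle mass and $\mu_1,\mu_2$ the outer ones. We choose units in which the gravitational constant and the angular velocity are $1$, and in which the outer bodies are at $(1,0,0)$ and $(a,0,0)$ relative to the middle one, with $a<0$. The equilibrium conditions are
\begin{equation}\label{euler}
\begin{aligned}
\mu_0+\mu_1&=1+\mu_2\big(a^{-2}-(1-a)^{-2}\big),\\
(\mu_0+\mu_2)a^{-2}&=-a+\mu_1\big(1-(1-a)^{-2}\big).
\end{aligned}
\end{equation}
For regular $a$, with $\epsilon=-1$, they determine $\mu_0$ and $\mu_1$ as affine functions of $\mu_2$, with coefficients rational in $a$. Since the relevant root of Euler's quintic is unique and simple, $\alpha=(a,\mu_2)$ is an analytic coordinate system on the space of mass ratios. For complex $\alpha$, the reduced Hamiltonian system is defined near the equilibrium whenever $a$ is regular and the masses, their sum and the moment of inertia are non-zero. It is reversible under $(y,t)\mapsto(-y,-t)$.

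Let $\widehat V_\alpha$ be the unreduced vector field for the two relative positions and their velocities in the rotating frame. It is also defined for $\mu_2=0$. The linearized gravitational acceleration acts as $2C$, $-C$, $-C$ on the $x$-, $y$- and $z$-components, for a $2\times2$ matrix $C$. The configuration is an eigenvector of $C$ with eigenvalue $1$. Taking the trace, we find the other eigenvalue
\[
c=\mu_0+\mu_1+\frac{\mu_0+\mu_2}{(-a)^3}+\frac{\mu_1+\mu_2}{(1-a)^3}-1=c(a)+\mu_2\,g(a).
\]
Here $g$ is rational, and $g\not\equiv0$ since $g(-1)=7/4$. For positive masses, \eqref{euler} shows that $c>1$.

For $c\neq1$, the linearization is thus the sum of two copies of \eqref{lin}, with constants $1$ and $c$. The first copy has the frequencies $0,0,\pm1,\pm1$. The reduction removes the zeros and the vertical pair, which leaves $(\omega_1,\dots,\omega_4)=(\nu,\omega,\sigma,1)$. So isolated resonances are simple for the reduced system.

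\medskip\noindent\textbf{Continuation of an obstruction.} Let $\hat a$ be a parameter of the restricted problem with an isolated obstructed resonance and $\hat c=c(\hat a)\notin\R$. On the curve $c(a)+\mu_2g(a)=\hat c$, the frequencies of $\widehat V_\alpha$ are constant, and $\omega,\nu,\sigma$ are simple eigenvalues. The recursion for \eqref{trunc} is uniquely solvable up to the last coefficient. Solvability of the last step is the vanishing of one rational function on the curve. If we normalize the eigenvectors at $(\hat a,0)$, this function is regular there.

At $(\hat a,0)$, the bodies $0$ and $1$ form an autonomous subsystem with frequencies $0$ and $\pm1$. Their components of $Y$ therefore vanish, and \eqref{trunc} reduces to the equation for $V_{\hat a}$. So the function is non-zero at $(\hat a,0)$. Hence the resonance is obstructed for $\widehat V_\alpha$ at all but finitely many points of each component of the curve through $(\hat a,0)$.

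At $(\hat a,0)$ the total mass is $1$ and the moment of inertia is $\mu_0\mu_1$. This is non-zero, since $\mu\in\{0,1\}$ would give $\hat c=1$. Moreover, $\mu_2\not\equiv0$ on these components. So the reduced system is defined at all but finitely many of their points.

A solution of \eqref{trunc} for the reduced system lifts to one for $\widehat V_\alpha$. Indeed, the rotation angle is found by a quadrature, whose divisors $\kappa\omega+\lambda\nu$ are non-zero. So the resonance is also obstructed for the reduced system, with finitely many exceptions.

\medskip\noindent\textbf{Conclusion.} Consider positive masses with $g(a)\ne0$, and let $c_0$ be their value of $c$. Take the $c_i$ from Proposition \ref{dense}, and choose $\hat a_i$ with $c(\hat a_i)=c_i$. For large $i$ we have $g(\hat a_i)\ne0$, so the irreducible curve $\mu_2=(c_i-c(a))/g(a)$ passes through $(\hat a_i,0)$. The given masses are a limit of non-exceptional points of these curves. This is assumption 2 of Theorem \ref{crit}. As before, it follows that the frequencies are rationally independent outside a negligible set.

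Next, take $\hat a$ from Lemma \ref{low}. By Lemma \ref{twist}, some branch of the twist is not identically zero. The twist is defined off an algebraic curve in the $(a,\mu_2)$-plane, and a loop around $c=0$ exchanges $\omega^2$ and $\sigma^2$. So no branch vanishes identically, and assumption 1 holds outside a negligible set. We apply Theorem \ref{crit} on countably many neighborhoods, and for each of the three choices of the middle body. \qed

\end{document}
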